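\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\st}{\operatorname{step}}
\newcommand{\bdy}{\partial}
\newcommand{\Net}{\mathcal{N}}
\newcommand{\Ports}{\mathcal{P}}

\title{Treewidth, volume, and non-Haken manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Maria and Purcell proved that the treewidth of a closed hyperbolic 3-manifold is at most linear in its volume, and asked whether this can be improved. They observed that for Agol's non-Haken manifolds, treewidth grows at least like the square root of the volume. We raise the exponent from $1/2$ to $1-\varepsilon$, for every $\varepsilon>0$: there are non-Haken hyperbolic 3-manifolds of arbitrarily large volume $v$ whose treewidth, Heegaard genus and mod~2 first Betti number all exceed $v^{1-\varepsilon}$. More generally, every orientable hyperbolic 3-manifold of volume $v$ is congruent, modulo any given integer, to one of volume $O(v^{1+\varepsilon})$ with no closed essential surface. The proof uses erasure codes to obstruct actions on trees.
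\end{abstract}

\maketitle

\section{Introduction}

We study how complicated a hyperbolic 3-manifold of given volume can be if it contains no closed essential surface. One measure of complexity is the \emph{treewidth} $\tw(M)$, which governs the running time of many algorithms on triangulations. Maria and Purcell~\cite{MP} proved that $\tw(M)\leq c\cdot\vol(M)$ for closed hyperbolic $M$, with $c$ universal. Linear bounds also hold for pathwidth and for Heegaard genus; see Husz\'ar~\cite{Huszar}.

Lower bounds on treewidth are harder to come by, since they must hold for every triangulation. Husz\'ar, Spreer, and Wagner~\cite[Theorem~4]{HSW} showed that if $M$ is closed, orientable, irreducible and non-Haken, then its Heegaard genus satisfies
\begin{equation}\label{Eqn:HSW}
g(M)<24\,(\tw(M)+1).
\end{equation}
Treewidth is always at most linear in genus~\cite{HS}, so for non-Haken manifolds the two invariants are comparable. The first non-Haken manifolds of large genus were built by Agol~\cite{Agol}. They have genus at least $n/2$ and volume $O(n^2)$. Pointing to this gap, Maria and Purcell asked for a family in which treewidth and volume are proportional, in order to decide whether their bound can be improved.

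Agol's construction uses a path of quadratic length in the pants graph, and the later examples of Li~\cite{Li} and Worden~\cite{Worden} are built on his path. Genus is linear in volume for expanding families of finite covers~\cite{LackenbyTau}, but no such family is known to be non-Haken. To our knowledge, the exponent $1/2$ has not been improved for non-Haken manifolds. We show that the correct exponent is $1$.

\begin{theorem}\label{Thm:Main}
For every $\varepsilon\in(0,1)$ there is a constant $C$ with the following property. For each $g\geq1$ there is a closed, orientable, non-Haken hyperbolic 3-manifold $M_g$ with
\[
H_1(M_g;\ZZ/2)\cong(\ZZ/2)^g \qquad\text{and}\qquad \vol(M_g)\leq C g^{1+\varepsilon}.
\]
Consequently $\vol(M_g)\to\infty$, and for large $g$ the treewidth and Heegaard genus of $M_g$, and the rank of $\pi_1(M_g)$, are all at least $\vol(M_g)^{1-\varepsilon}$.
\end{theorem}

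Thus the volume in the Maria--Purcell bound cannot be replaced by any smaller power, even for non-Haken manifolds. We do not obtain exact proportionality. Whether Theorem~\ref{Thm:Main} holds with $\varepsilon=0$ is left open.

The same construction can be started from any manifold. A 3-manifold is \emph{small} if it is irreducible and every closed two-sided incompressible surface in it is boundary parallel. Two 3-manifolds are \emph{congruent modulo $q$} if they are related by surgeries on knots along slopes $\mu+qn\lambda$, where $\mu$ is the meridian, $\lambda$ is any longitude, and $n\in\ZZ$. Relations of this kind were studied by Lackenby~\cite{LackenbyFox} and Gilmer~\cite{Gilmer}. Congruence preserves the quotient of the fundamental group by all $q$-th powers, and hence preserves $H_1(\,\cdot\,;\ZZ/q)$.

\begin{theorem}\label{Thm:Congruent}
For every $\varepsilon>0$ there is a constant $C$ with the following property. For any orientable finite volume hyperbolic 3-manifold $N$ and any $q\geq1$, there is a small hyperbolic 3-manifold $M$, congruent to $N$ modulo $q$, with $\vol(M)\leq C\vol(N)^{1+\varepsilon}$.
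\end{theorem}

We also obtain small hyperbolic manifolds with $r$ cusps and volume $O(r^{1+\varepsilon})$; see Corollary~\ref{Cor:Cusps}. Agol's examples give $O(r^2)$, and the volume must be at least linear in $r$~\cite{Adams}.

\subsection{Filters, codes, and actions on trees}

As in~\cite{Agol}, we twist along a link and use a theorem of Hatcher~\cite{Hatcher} to move essential surfaces off the surgery cores. The volume is bounded by the size of the link exterior, however large the twists. So we want an economical link in a thickened surface such that, in any action on a tree, if each core fixes a vertex then the whole group does. We call this a \emph{filter}. The main step, Theorem~\ref{Thm:Filter}, is that there are filters of genus $g$ with $O(g^{1+\varepsilon})$ tetrahedra.

The construction is recursive, and is shaped like the switching networks of Clos~\cite{Clos}. We attach $2k+1$ filters, each of genus about $g/2k$, to a chain of pieces of bounded size. An edge of the tree divides the smaller filters into two camps. The chain is designed so that the larger camp, whichever it is, pulls everything to its own side. Its pieces are given by Heegaard diagrams whose intersection pattern is a version of Ar\i kan's polar code~\cite{Arikan}.

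\subsection{Outline}
Section~\ref{Sec:Prelim} collects facts on trees, surgery, and triangulations. Section~\ref{Sec:Filters} defines filters and builds one in each genus, with no attention to size. We construct the codes in Section~\ref{Sec:Codes} and turn them into 3-manifolds in Section~\ref{Sec:Segments}. The recursion is carried out in Section~\ref{Sec:Recursion}, and the theorems above are deduced in Section~\ref{Sec:Small}.

\section{Trees, surgery, and triangulations}\label{Sec:Prelim}

Our 3-manifolds are compact, connected and oriented, and a cusped hyperbolic manifold is identified with its compact core. A \emph{one-holed surface} is a compact connected oriented surface with one boundary component. Triangulations are generalised triangulations, as in~\cite{MP}. The treewidth of a 3-manifold is the least treewidth of the dual graph of a triangulation; we use it only through~\eqref{Eqn:HSW}. We use the geometrisation theorem, including the Poincar\'e conjecture~\cite{KleinerLott}.

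\subsection{Actions on trees}
Groups act on simplicial trees without inversions; see~\cite{Serre}. To avoid keeping track of basepoints, we use covering spaces, which need not be connected. Sections are always continuous.

A connected subspace $A\subset X$ \emph{generates} $X$ if $\pi_1(A)\to\pi_1(X)$ is onto. Equivalently, for every covering space of $X$, every section over $A$ extends over $X$.

Suppose $\pi_1(X)$ acts on a tree. The action on the vertices defines a covering space of $X$. Each fibre is the vertex set of a copy of the tree, and path lifting acts by isomorphisms of trees. A connected subspace $A$ is \emph{elliptic} if this covering has a section over $A$, that is, if the image of $\pi_1(A)$ fixes a vertex.

For distinct vertices $\sigma,\sigma'$ of a tree, let $\st(\sigma,\sigma')$ be the neighbour of $\sigma$ on the geodesic $[\sigma,\sigma']$. Two sections $\sigma,\sigma'$ over a connected set are at constant distance. If they are distinct, then $\st(\sigma,\sigma')$ is again a section. For any third vertex $\omega$,
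\begin{equation}\label{Eqn:Step}
\begin{aligned}
\sigma'\notin[\sigma,\omega] &\ \Longrightarrow\ \st(\sigma',\sigma)=\st(\sigma',\omega),\\
\sigma'\in[\sigma,\omega] &\ \Longrightarrow\ \st(\sigma,\sigma')=\st(\sigma,\omega).
\end{aligned}
\end{equation}
Which case occurs depends only on the three distances between $\sigma$, $\sigma'$ and $\omega$.

\subsection{Forcing links}
Let $L=K_1\cup\dots\cup K_m$ be a framed link in the interior of a 3-manifold $X$, with meridians $\mu_j$ and longitudes $\lambda_j$. For $n\in\ZZ^m$, let $X_n$ be the result of surgery along the slopes $\mu_j+n_j\lambda_j$. The core of the $j$-th new solid torus is isotopic to $\lambda_j$.

\begin{definition}
The link $L$ is \emph{forcing} if the following holds for every $n\in\ZZ^m$. Whenever $\pi_1(X_n)$ acts on a tree and all the cores are elliptic, $X_n$ is elliptic.
\end{definition}

The next statement is the form in which we use Agol's strategy.

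\begin{proposition}\label{Prop:Generic}
Let $L$ be a forcing link in a 3-manifold $N$ with empty or toral boundary, and let $q\geq1$. Then $N_n$ is small for some $n\in(q\ZZ)^m$.
\end{proposition}

\begin{proof}
Choose $n_1,\dots,n_m$ in turn. Let $E_j$ be the exterior of $L$ with the first $j-1$ tori filled along the slopes already chosen. By Hatcher's theorem~\cite{Hatcher}, only finitely many slopes on the $j$-th torus are realised by two-sided, incompressible, $\bdy$-incompressible surfaces in $E_j$ whose entire boundary lies on that torus. (If $E_j$ is reducible, apply the theorem to the prime summand containing the torus. Disc swaps move an incompressible surface off the decomposing spheres without changing its boundary.) Choose $n_j\in q\ZZ$ so that $\mu_j+n_j\lambda_j$ is not among these slopes.

Call a closed two-sided surface in $N_n$, possibly disconnected, \emph{splitting} if $\pi_1(N_n)$ fixes no vertex of its dual tree. If $N_n$ is not small, it contains a splitting surface. Surgery along an embedded disc takes a splitting surface to a splitting surface, because the vertices of the new dual tree map equivariantly to those of the old one.

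Suppose some splitting surface misses the cores of index greater than $j$. Among these, choose $F$ transverse to the $j$-th core and meeting it in the fewest points. After compressions, $F\cap E_j$ is incompressible. It is also $\bdy$-incompressible: a $\bdy$-compressing disc would join two adjacent boundary curves, and give an isotopy of $F$ removing two intersection points. By the choice of $n_j$, the surface $F$ misses the $j$-th core.

By downward induction on $j$, if $N_n$ is not small then some splitting surface misses all the cores. The cores are elliptic in its dual tree, which contradicts the hypothesis on $L$.
\end{proof}

\subsection{Changing a boundary triangulation}
We use two results of Disarlo and Parlier~\cite{DP}. First, an arc joining vertices of a triangulated surface, and crossing the edges $c$ times, can be made an edge by at most $c$ flips~\cite[Section~2.2]{DP}. Second, any two one-vertex triangulations of a one-holed surface of genus $g\geq 1$ are related, up to orientation preserving homeomorphism, by $O(g\log(g+1))$ flips~\cite[Theorem~4.3]{DP}.

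\begin{lemma}\label{Lem:Flips}
Let $X$ be a triangulated 3-manifold, and let $S\subset\bdy X$ be a one-holed surface of positive genus that is a subcomplex with $t$ triangles. After attaching $O(t\log t)$ tetrahedra along $S$, without changing the homeomorphism type of $X$, and shrinking $S$ by an isotopy, we may assume that $S$ has a one-vertex triangulation of any prescribed oriented combinatorial type.
\end{lemma}

\begin{proof}
A flip or a 3--1 move on the boundary is realised by attaching one tetrahedron. A loop parallel to $\bdy S$ and based at a boundary vertex crosses each edge at most twice. Make it an edge by $O(t)$ flips, and replace $S$ by the surface it bounds. An interior vertex of degree $d$ can be removed by $O(d)$ flips and a 3--1 move. When $v$ interior vertices remain, one has degree at most $3t/v$. So all of them can be removed in $O(\sum_{v\leq t}t/v)=O(t\log t)$ moves. Finally, apply the second result above.
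\end{proof}

\section{Filters exist in every genus}\label{Sec:Filters}

\begin{definition}\label{Def:Filter}
A \emph{filter of genus $g\geq1$} is a 3-manifold $V$ with a forcing link $L$, such that:
\begin{enumerate}
\item $\bdy V=S^-\cup S^+$, where the \emph{faces} $S^\pm$ are one-holed surfaces of genus $g$ meeting along their common boundary;
\item for every $n$, each face generates $V_n$.
\end{enumerate}
Its \emph{size} is the least number of tetrahedra in a triangulation of the exterior of $L$ that restricts to a one-vertex triangulation of each face. This is finite by Lemma~\ref{Lem:Flips}.
\end{definition}

\begin{remark}\label{Rem:Product}
The manifold $V$ is a product. Indeed, its connected boundary generates it, so it is a handlebody of genus $2g$. Then $\pi_1(S^-)\to\pi_1(V)$ is a surjection between free groups of the same rank, hence an isomorphism. So $(V,S^-)\cong(S^-\times[0,1],S^-\times\{0\})$ by~\cite[Theorem~10.2]{Hempel}.
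\end{remark}

\begin{lemma}\label{Lem:Bridge}
Let a group act on a tree. Suppose the subgroups $G=\langle C,x\rangle$ and $G'=\langle C,y\rangle$ each fix a vertex, where $C$ is a subgroup. If $xy^{-1}$ fixes a vertex, or if $cxyx^{-1}y^{-1}$ fixes a vertex for some $c\in C$, then $G$ and $G'$ fix a common vertex.
\end{lemma}

\begin{proof}
Otherwise, let $[v,v']$ be the shortest path from the fixed tree of $G$ to that of $G'$. The group $C$ fixes it pointwise. Hence $x^{\pm1}$ and $cx$ fix $v$ but move the first edge, while $y^{\pm1}$ fix $v'$ but move the last edge. For an alternating product of even length of such elements, the successive translates of $[v,v']$ fit together without backtracking to form an axis. So the product fixes no vertex.
\end{proof}

\begin{proposition}\label{Prop:Base}
There is a filter of every genus $g\geq1$.
\end{proposition}

\begin{proof}
Call a compact surface $S$ \emph{good} if $S\times[0,1]$ contains a forcing link made of curves in level surfaces, with the surface framing. Surgery on such a link amounts to regluing along levels by powers of Dehn twists, so the result is again a product. It therefore suffices to show that one-holed surfaces are good. An annulus is good, using its core.

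Suppose $A,A'$ are good subsurfaces of the interior of $S$, with a common basepoint. Place their links in $A\times[0,\frac12]$ and $A'\times[\frac12,1]$, and add a level curve parallel and close to each component of $\bdy S$. After surgery, consider an action in which the cores are elliptic. In the level $S\times\{\frac12\}$, the subsurfaces $A$ and $A'$ and the boundary curves are then elliptic. We apply this in two cases.

Let $S$ be one-holed of genus $g+1\geq 1$, with standard generators $a_1,b_1,\dots,a_g,b_g,x,y$. Let $C$ be generated by the $a_i$ and $b_i$, so that $\bdy S$ represents $cxyx^{-1}y^{-1}$ with $c\in C$. Take $A$ and $A'$ to be neighbourhoods of the bouquets that omit $y$ and $x$ respectively. These are two-holed surfaces of genus $g$. If they are good, then so is $S$, by Lemma~\ref{Lem:Bridge}.

Now let $S$ be two-holed of genus $g\geq1$. Take a standard bouquet of $2g$ loops whose neighbourhood $A$ is one-holed of genus $g$. Let $x$ be one loop, and let $C$ be generated by the others. Push the middle of $x$ across a boundary component of $S$ to obtain a loop $y$, and a new bouquet with neighbourhood $A'\cong A$. Then $C$, $x$ and $y$ generate $\pi_1(S)$, and $xy^{-1}$ is peripheral. If $A$ is good, then so is $S$, again by Lemma~\ref{Lem:Bridge}.

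The proposition follows by alternating the two cases.
\end{proof}

\section{Codes that can be read in both directions}\label{Sec:Codes}

This section is purely combinatorial.

\begin{definition}
A \emph{code} with a finite set $\Ports$ of \emph{ports} is a finite simple bipartite graph. Its two classes of nodes are called \emph{variables} and \emph{checks}, and some of the variables are labelled by a port. For $I\subset\Ports$, a variable is \emph{$I$-free} unless it is labelled by an element of $I$.
\begin{itemize}
\item $I$ is \emph{forward} if for every non-empty set of $I$-free variables, some check is adjacent to exactly one of them.
\item $I$ is \emph{backward} if for every non-empty set of checks, some $I$-free variable is adjacent to exactly one of them.
\end{itemize}
\end{definition}

In coding theory, the first condition says that the $I$-free variables contain no stopping set~\cite{Di}. The second is its transpose.

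\begin{proposition}\label{Prop:Code}
Let $k\geq3$ and $\Ports=I_0\sqcup I_1$, with $|I_0|=k$ and $|I_1|=k+1$. There are an even integer $\ell$ and a code with the following properties.
\begin{enumerate}
\item Every $I\subset\Ports$ is forward or backward, and $I_0$ is both.
\item Port $i$ labels $2\ell_i$ variables, for integers $1\leq\ell_i\leq\ell/k$ with $\sum_{i\in I_0}\ell_i=\sum_{i\in I_1}\ell_i=\ell/2$.
\item There are exactly $\ell$ more checks than unlabelled variables.
\end{enumerate}
\end{proposition}

\subsection{The polar transform}
The following graphs, and the decoding order in Lemma~\ref{Lem:Peel}, come from~\cite{Arikan}. We define a graph $\Net_m$ with $2^m$ distinguished variables called \emph{leaves}, and $2^m$ variables called \emph{outputs}. The outputs are indexed by words $u\in\{\wedge,\vee\}^m$, ordered lexicographically with $\wedge<\vee$.

The graph $\Net_0$ is a single variable, which is both leaf and output. To form $\Net_{m+1}$, take two copies of $\Net_m$, called its \emph{halves}, with outputs $a_u$ and $b_u$. For each $u$, add a variable $x_u$ and a check adjacent to $a_u$, $b_u$ and $x_u$. The leaves are those of the two halves. The output indexed by $u\wedge$ is $x_u$, and the output indexed by $u\vee$ is $b_u$.

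For a set $A$ of leaves, define $u(A)\in\{0,1\}$ as follows. If $m=0$, it is $1$ exactly when $A$ contains the leaf. If $A',A''$ are the parts of $A$ in the two halves, then
\[
(u\wedge)(A)=\min\{u(A'),u(A'')\},\qquad (u\vee)(A)=\max\{u(A'),u(A'')\}.
\]
By induction, $\sum_u u(A)=|A|$. Put $E(A)=\{u:u(A)=0\}$. For a set $E$ of words, let $\Net_m(E)$ be $\Net_m$ with an extra check of degree one attached to each output indexed by $E$.

\begin{lemma}\label{Lem:Peel}
The variables outside $A$ and the checks of $\Net_m(E(A))$ can be listed as $v_1,\dots,v_r$ and $c_1,\dots,c_r$, so that $c_j$ is adjacent to $v_j$ and to no $v_i$ with $i>j$.
\end{lemma}

\begin{proof}
Regard the variables in $A$ as known. We may \emph{learn} a variable when it is the only unknown neighbour of some check. We claim that in $\Net_m$:
\begin{itemize}
\item[(a)] if $u(A)=1$ and the outputs before $u$ are known, then output $u$ can be learnt;
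\item[(b)] if all outputs are known, then all variables can be learnt.
\end{itemize}
Both are trivial for $m=0$. In $\Net_{m+1}$, knowing $x_u$ and $b_u$ lets us learn $a_u$, which gives (b) by induction. For (a), consider the word $u\wedge$ or $u\vee$. The earlier outputs give $a_w$ and $b_w$ for all $w<u$. By induction we learn $a_u$ if $u(A')=1$, and $b_u$ if $u(A'')=1$. If $(u\wedge)(A)=1$, we learn both, and hence $x_u$. If $(u\vee)(A)=1$, we learn one of them; since $x_u$ is an earlier output, we learn $b_u$. This proves the claim.

In $\Net_m(E(A))$, the extra checks give the outputs with $u(A)=0$. So we learn all outputs in order, and then all variables. No check is used twice. Since $|E(A)|=2^m-|A|$, there are as many checks as variables outside $A$, so every check is used. List variables and checks in their order of use.
\end{proof}

Suppose each leaf belongs to $A$ independently with probability $p$. Let $Z_u(p)$ be the probability that $u(A)=1$. Then $Z_{u\wedge}=Z_u^2$ and $Z_{u\vee}=2Z_u-Z_u^2$. We need an estimate that controls all words at once, rather than most of them.

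\begin{lemma}\label{Lem:Sharp}
For $0<p<p'<1$,
\[
\sum_{u\in\{\wedge,\vee\}^m}\min\{Z_u(p),\,1-Z_u(p')\}\longrightarrow0\qquad\text{as }m\to\infty.
\]
\end{lemma}

\begin{proof}
Write $x=Z_u(p)$ and $y=Z_u(p')$, so $0<x<y<1$. The substitution $(x,y)\mapsto(1-y,1-x)$ exchanges the roles of $\wedge$ and $\vee$. Choose $r>1$ so that
\[
x\leq y^r\qquad\text{and}\qquad 1-y\leq(1-x)^r
\]
for the empty word. These inequalities then hold for all words. Indeed, the first is clearly preserved by $\wedge$, and it is preserved by $\vee$ because $2-y^r\leq(2-y)^r$. The second follows by symmetry.

Put $\rho_u=x(1-y)/(y(1-x))<1$. Appending $\wedge$ or $\vee$ multiplies $\rho_u$ by, respectively,
\[
a=\frac{x(1+y)}{y(1+x)}=1-(1-\rho_u)\frac{1-x}{1+x},\qquad
b=\frac{(2-x)(1-y)}{(2-y)(1-x)}=1-(1-\rho_u)\frac{y}{2-y}.
\]
We first show that $\rho_u\to0$ uniformly as $m\to\infty$. If not, then since $a,b<1$, K\"onig's lemma gives an infinite word along which $\rho_u$ decreases to a positive limit. The factors used tend to $1$. So eventually $\wedge$ is appended only when $x>0.9$, and $\vee$ only when $y<0.1$. From then on the letter cannot change. But repeating $\wedge$ sends $x$ to $0$, and repeating $\vee$ sends $y$ to $1$. This is a contradiction.

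Now fix $\eta>0$ with $1+2\eta<r$, and put $\phi_u=\rho_u^{1/2}\,(y(1-x))^{-\eta}$. Then $\phi_u\geq\min\{x,1-y\}$, and
\[
\frac{\phi_{u\wedge}+\phi_{u\vee}}{\phi_u}=a^{1/2}\,(y(1+x))^{-\eta}+b^{1/2}\,((2-y)(1-x))^{-\eta}.
\]
For long words $x(1-y)\leq\rho_u$ is small, so by symmetry we may assume that $x$ is small. The first term is at most $\sqrt2\,x^{1/2-(1/2+\eta)/r}$, which tends to $0$ with $x$. As $x\to0$, the second term tends, uniformly in $y$, to
\[
\Big(\frac{2-2y}{2-y}\Big)^{1/2}(2-y)^{-\eta}.
\]
This function is continuous and less than $1$ on $[0,1]$. Hence there is $\theta<1$ with $\phi_{u\wedge}+\phi_{u\vee}\leq\theta\phi_u$ for all sufficiently long words, and the lemma follows.
\end{proof}

\subsection{Assigning the ports}

\begin{proof}[Proof of Proposition~\ref{Prop:Code}]
Take $m$ large and $\ell=2^m$. Label the leaves of $\Net_m$ at random, as follows. For each leaf of the first half, choose one of the classes $I_0,I_1$ by a fair coin, and give the corresponding leaf of the second half the other class. Then label each leaf by a uniformly random port in its class. All choices are independent. Exactly $\ell/2$ leaves belong to each class.

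Let $A_I$ be the set of leaves labelled in $I$. Within either half, the leaves belong to $A_I$ independently, with probability
\[
p(I)=\frac{|I\cap I_0|}{2k}+\frac{|I\cap I_1|}{2(k+1)}.
\]
Since $k$ and $k+1$ are coprime, $p(I)=1/2$ only for $I=I_0$ and $I=I_1$. The sets $A_{I_0}$ and $A_{I_1}$ differ by exchanging the halves, so $E(A_{I_0})=E(A_{I_1})$. Call this set $E$. It has $\ell/2$ elements.

Suppose $1/2<p(I)<1$. In a given half, and for a given word $u$ of length $m-1$, the probability that $u(A_I)<u(A_{I_0})$ is at most $\min\{Z_u(1/2),1-Z_u(p(I))\}$. By Lemma~\ref{Lem:Sharp}, with probability tending to $1$ this occurs for no word in either half. Taking minima and maxima then gives $E(A_I)\subset E$. Similarly, if $0<p(I)<1/2$ then $E(A_I)\supset E$ with probability tending to $1$. The corresponding inclusions for $p(I)=1$ and $p(I)=0$ are trivial.

The number of sets $I$ does not depend on $m$. So for large $m$, some labelling satisfies all these inclusions. By the law of large numbers, we may also require that the number $\ell_i$ of leaves labelled $i$ satisfies $1\leq\ell_i\leq\ell/k$.

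Consider the code $\Net_m(E)$, and apply Lemma~\ref{Lem:Peel} to $A_I$. If $E(A_I)\subset E$, then every $c_j$ is a check of the code. Given a non-empty set of $I$-free variables, let $v_j$ be its first element. Then $c_j$ is adjacent to exactly one element of the set, so $I$ is forward. If $E(A_I)\supset E$, then every check of the code is some $c_j$. Given a non-empty set of checks, let $c_j$ be its last element. Then $v_j$ is adjacent to exactly one element of the set, so $I$ is backward.

This proves (1) for $\Net_m(E)$, which has $\ell/2$ more checks than unlabelled variables. The disjoint union of two copies satisfies (1), (2) and (3).
\end{proof}

\section{From codes to 3-manifolds}\label{Sec:Segments}

Fix a code as in Proposition~\ref{Prop:Code}. We realise it by a Heegaard diagram with arcs, much like the bordered diagrams of~\cite{LOT}.

Let $H$ be a one-holed surface, and let $\bdy_i\subset\bdy H$, for $i\in\Ports$, be disjoint closed intervals, with those indexed by $I_0$ consecutive. Choose transverse, properly embedded 1-manifolds $\alpha,\beta\subset H$ as follows.
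\begin{itemize}
\item $\alpha$ has a circle for each unlabelled variable, and an arc with both ends in the interior of $\bdy_i$ for each variable labelled $i$. Along $\bdy_i$, the ends of these arcs occur in the pattern $1,2,1,2,3,4,3,4,\dots$.
\item $\beta$ has a circle for each check.
\item A component of $\alpha$ crosses a component of $\beta$ once if the corresponding nodes are adjacent, and otherwise misses it.
\item The complement $J=H-(\alpha\cup\beta)$ is connected.
\end{itemize}
To obtain such a diagram, draw the curves immersed in a disc, so that all adjacent pairs cross. Keep one crossing for each adjacent pair, and remove every other crossing by adding a handle. Then join up the complementary regions by more handles.

Form $U$ from $H\times[0,1]$ by attaching 2-handles along the circles of $\alpha\times\{0\}$ and $\beta\times\{1\}$. We call $U$ a \emph{segment}, and identify $H$ with its middle level. Note that $H$ generates $U$.

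Let $B_i\subset H$ be the union of thin bands around the arcs labelled $i$, and put
\[
P_i=(\bdy_i\times[0,1])\cup(B_i\times\{0\}),\qquad P_I=\bigcup_{i\in I}P_i.
\]
Let $\Sigma^+\subset\bdy U$ be $H\times\{1\}$ compressed along $\beta$. Let $\Sigma^-\subset\bdy U$ be $H\times\{0\}$ with the bands removed, compressed along the circles of $\alpha$. Both are connected, since $J$ is. By the pattern of the ends of the arcs, $\Sigma^-$, $\Sigma^+$ and $P_i$ are one-holed surfaces, $P_i$ has genus $\ell_i$, and $P_i$ meets each of $\Sigma^\pm$ in a single arc. The rest of $\bdy U$ consists of rectangles.

Removing the bands lowers the genus by $\sum_i\ell_i=\ell$. So by Proposition~\ref{Prop:Code}(3), the surfaces $\Sigma^\pm$ have the same genus, which we call the \emph{end genus} of $U$. By adding handles to $J$, we obtain segments of every sufficiently large end genus.

For any covering space of $U$, vertical path lifting identifies sections over $\Sigma^-$ with sections over $H-\alpha$, and sections over $\Sigma^+$ with sections over $H-\beta$. Let $\tau$ be a section over $J$. At a point of $\alpha\cup\beta$ other than a crossing, $\tau$ has a limit from each side, and we say it \emph{jumps} there if these differ. A component of $\alpha$ or $\beta$ is \emph{clear} if $\tau$ jumps nowhere on it. We say $\tau$ is \emph{uniform along $\alpha$} if, on each component of $\alpha$, it jumps everywhere or nowhere. Uniformity along $\beta$ is defined in the same way.

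\begin{lemma}\label{Lem:Jumps}
Let $\tau$ be a section over $J$ of a covering space of $U$.
\begin{enumerate}
\item Suppose $I$ is forward, $\tau$ is uniform along $\alpha$, and the arcs labelled in $I$ are clear. Then every component of $\alpha$ is clear.
\item Suppose $I$ is backward and $\tau$ is uniform along $\beta$. Suppose each arc labelled outside $I$ has a parallel copy along which path lifting carries the value of $\tau$ at one end to its value at the other. Then every component of $\beta$ is clear.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose lifting along a path carries the initial value of $\tau$ to its final value. Then $\tau$ cannot jump exactly once along the path. This applies to a parallel copy of any circle of $\alpha$ or $\beta$, since these are null-homotopic in $U$. In (2), it also applies to the given copies of arcs.

In (1), the components of $\alpha$ that are not clear form a set of $I$-free variables. By the above, no check is adjacent to exactly one of them, so the set is empty. In (2), no $I$-free variable is adjacent to exactly one of the checks that are not clear, so again there are none.
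\end{proof}

\begin{lemma}\label{Lem:Generate}
If $I$ is forward, then $\Sigma^-\cup P_I$ generates $U$. If $I$ is backward, then $\Sigma^+\cup P_{\Ports-I}$ generates $U$.
\end{lemma}

\begin{proof}
A section over $\Sigma^-\cup P_I$ gives a section over $H-\alpha$ for which the arcs labelled in $I$ are clear. Its two limits along a component of $\alpha$ are sections over that component, so it is uniform along $\alpha$. By Lemma~\ref{Lem:Jumps}(1) it extends over $H$, and hence over $U$.

A section over $\Sigma^+\cup P_{\Ports-I}$ gives a section over $H-\beta$, which is likewise uniform along $\beta$. For $i\notin I$, it agrees on $\bdy_i$ with a section over $\bdy_i\cup B_i$. Thus Lemma~\ref{Lem:Jumps}(2) applies, using parallel copies in $B_i$, and the section extends over $U$.
\end{proof}

We now come to the key property of segments.

\begin{proposition}\label{Prop:Segment}
Suppose $\pi_1(U)$ acts on a tree, and $\Sigma^-$, $\Sigma^+$ and all the $P_i$ are elliptic. Then $U$ is elliptic.
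\end{proposition}

\begin{proof}
Choose sections $\sigma^-$ over $H-\alpha$ and $\sigma^+$ over $H-\beta$. Since $J$ is connected, they are at a constant distance $D$ over $J$. Choose them so that $D$ is minimal. If $D=0$, they combine to give a section over $H-(\alpha\cap\beta)$, which generates $U$, and we are done. So suppose $D>0$.

Choose a section $\omega_i$ over each $P_i$. As $P_i\cap\Sigma^-$ and $P_i\cap\Sigma^+$ are connected, the three distances between $\sigma^-$, $\sigma^+$ and $\omega_i$ are the same at all points of $\bdy_i\cap J$. Let $I$ be the set of ports $i$ for which $\sigma^+\notin[\sigma^-,\omega_i]$ at these points. By Proposition~\ref{Prop:Code}(1), $I$ is forward or backward.

Suppose $I$ is forward, and put $\tau=\st(\sigma^+,\sigma^-)$ over $J$. At a point of $\alpha-\beta$, the section $\sigma^+$ is continuous, and the two limits of $\sigma^-$ are both at distance $D$ from it. So $\tau$ jumps if and only if these two limits are at distance $2D$ from each other. That distance is constant along each component of $\alpha$. Hence $\tau$ is uniform along $\alpha$.

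For $i\in I$, we have $\tau=\st(\sigma^+,\omega_i)$ on $\bdy_i\cap J$, by~\eqref{Eqn:Step}. The right side is continuous on all of $\bdy_i$, so the arcs labelled $i$ are clear. By Lemma~\ref{Lem:Jumps}(1), $\tau$ extends over $H-\beta$. It is at distance $D-1$ from $\sigma^-$, contradicting the minimality of $D$.

Suppose instead that $I$ is backward, and put $\tau=\st(\sigma^-,\sigma^+)$. By the same argument, $\tau$ is uniform along $\beta$. For $i\notin I$, we have $\tau=\st(\sigma^-,\omega_i)$ on $\bdy_i\cap J$, by~\eqref{Eqn:Step}. The right side is a section over $P_i\cap\Sigma^-$, which contains a parallel copy of every arc labelled $i$. By Lemma~\ref{Lem:Jumps}(2), $\tau$ extends over $H-\alpha$. It is at distance $D-1$ from $\sigma^+$, which is again a contradiction.
\end{proof}

\section{Filters of almost linear size}\label{Sec:Recursion}

\begin{theorem}\label{Thm:Filter}
For every $\varepsilon>0$ there is a constant $C$ such that, for each $g\geq1$, there is a filter of genus $g$ and size at most $Cg^{1+\varepsilon}$.
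\end{theorem}

We first describe the recursive step. Fix a code as in Proposition~\ref{Prop:Code}, a segment $U$ of end genus $s\geq1$, a filter $F$ of genus $s$, and an integer $W\geq1$. Stack copies of $F$ and $U$ alternately, to form a chain
\[
Q=F_0\cup U_1\cup F_1\cup\dots\cup U_W\cup F_W.
\]
Here $\Sigma^-\subset U_w$ is glued to the positive face of $F_{w-1}$, and $\Sigma^+\subset U_w$ to the negative face of $F_w$. Use the same gluing maps at every stage, chosen so that the copies of $P_i$ in consecutive segments meet along their arcs in $\bdy\Sigma^\pm$. The $W$ copies of $P_i$ then form a one-holed surface $Y_i\subset\bdy Q$ of genus $W\ell_i$.

For each port $i$, take a filter $V^i$ of genus $W\ell_i$ and glue one of its faces to $Y_i$. Call its other face $Y_i'$. Let $V$ be the resulting manifold, and let $L$ be the union of the links in all the $F_w$ and $V^i$.

The boundary of $V$ consists of the negative face of $F_0$, the positive face of $F_W$, the surfaces $Y_i'$, and strips between the $Y_i'$. Two of the strips separate $I_0$ from $I_1$. Cutting along the middle of each divides the union of the $Y_i'$ and the strips into two parts. Let $S^-$ be the union of the negative face of $F_0$ with the part indexed by $I_0$. Let $S^+$ be the union of the positive face of $F_W$ with the other part. Both are one-holed surfaces of genus $s+W\ell/2$.

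\begin{lemma}\label{Lem:Step}
The pair $(V,L)$ is a filter with faces $S^\pm$.
\end{lemma}

\begin{proof}
Fix any surgery parameters, and keep the same names for the surgered pieces. Let $Q_w=F_0\cup U_1\cup\dots\cup F_w$. Extending sections over one piece at a time, using Lemma~\ref{Lem:Generate} and Definition~\ref{Def:Filter}(2), gives the following.
\begin{itemize}
\item[(a)] If $I$ is forward, then the union of the negative face of $F_0$ with the sets $Y_i\cap Q_w$, for $i\in I$, generates $Q_w$.
\item[(b)] If $I$ is backward, then the union of the positive face of $F_w$ with the sets $Y_i\cap Q_w$, for $i\notin I$, generates $Q_w$.
\end{itemize}
Moreover $Q$ generates $V$, since $Y_i$ generates $V^i$. A section over $S^-$ extends over $V^i$ for $i\in I_0$, then over $Q$ by (a), and then over $V$. So $S^-$ generates $V$. Since $I_0$ is also backward, (b) shows in the same way that $S^+$ generates $V$.

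It remains to show that $L$ is forcing. Let $\pi_1(V)$ act on a tree so that the cores are elliptic. Then each $F_w$ and each $V^i$ is elliptic. Choose sections $\omega_i$ over the $Y_i$. By Proposition~\ref{Prop:Segment}, each $U_w$ is elliptic. We show by induction that $Q_w$ is elliptic, starting from $Q_0=F_0$.

Choose sections $\sigma$ over $Q_{w-1}$ and $\sigma'$ over $U_w$ whose distance $D$ over $\Sigma=Q_{w-1}\cap U_w$ is minimal. Suppose $D>0$. Let $I$ be the set of ports $i$ with $\sigma'\notin[\sigma,\omega_i]$ over the arc $Y_i\cap\Sigma$.

If $I$ is forward, consider $\st(\sigma',\sigma)$ over $\Sigma$, and $\st(\sigma',\omega_i)$ over $Y_i\cap U_w$ for $i\in I$. By~\eqref{Eqn:Step} these agree on their overlaps, so by Lemma~\ref{Lem:Generate} they extend to a section over $U_w$. It is at distance $D-1$ from $\sigma$. If $I$ is backward, consider $\st(\sigma,\sigma')$ over $\Sigma$, and $\st(\sigma,\omega_i)$ over $Y_i\cap Q_{w-1}$ for $i\notin I$. By~\eqref{Eqn:Step} and (b), these extend to a section over $Q_{w-1}$ at distance $D-1$ from $\sigma'$. Both cases contradict minimality.

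Thus $D=0$, and $Q_{w-1}\cup U_w$ is elliptic. It generates $Q_w$, which completes the induction. Finally $Q=Q_W$ generates $V$, so $V$ is elliptic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Filter}]
Let $f(g)$ be the least size of a filter of genus $g$. It is finite by Proposition~\ref{Prop:Base}. Choose $k\geq3$ with $(2/k)^\varepsilon\leq1/4$, and fix a code for this $k$. Fix segments of $\ell/2$ consecutive positive end genera, and a filter and gluing maps for each. Implied constants below depend only on these finitely many choices.

Every large $g$ can be written as $s+W\ell/2$, where $s$ is one of the chosen end genera and $W\geq1$. Apply Lemma~\ref{Lem:Step}, using filters $V^i$ of least size. Their genera $g_i=W\ell_i$ satisfy
\[
1\leq g_i\leq 2g/k\qquad\text{and}\qquad\sum_i g_i\leq2g.
\]

The chain $Q$ repeats fixed pieces with fixed gluing maps. So the exterior of its link has a triangulation with $O(g)$ tetrahedra, in which the $Y_i$, the two outer faces, and the two cutting arcs are subcomplexes. By Lemma~\ref{Lem:Flips}, at a total cost of $O(g\log g)$ tetrahedra we may match each $Y_i$ to the triangulation of a face of $V^i$. Attach the $V^i$. As their faces have one vertex, $\bdy V$ now has $O(g)$ triangles. Applying Lemma~\ref{Lem:Flips} to $S^-$, and then to its complement, gives one-vertex faces at a further cost of $O(g\log g)$. Hence there are constants $C_0$ and $g_0$ such that, for $g\geq g_0$,
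\[
f(g)\leq\sum_i f(g_i)+C_0\,g^{1+\varepsilon}.
\]

Choose $C\geq2C_0$ so that $f(g)\leq Cg^{1+\varepsilon}$ for $g<g_0$. Since
\[
\sum_i g_i^{1+\varepsilon}\leq2g\,(2g/k)^\varepsilon\leq\tfrac12\,g^{1+\varepsilon},
\]
the same bound follows for all $g$ by induction.
\end{proof}

\section{Small manifolds of almost linear volume}\label{Sec:Small}

Both theorems of the introduction follow from the next one.

\begin{theorem}\label{Thm:General}
For every $\varepsilon>0$ there is a constant $C$ with the following property. Let $X$ be a 3-manifold with empty or toral boundary, triangulated with $t$ tetrahedra. Let $N$ be obtained by Dehn filling some, possibly none, of its boundary components, and let $q\geq1$. Then $N$ is congruent modulo $q$ to a small hyperbolic 3-manifold of volume at most $Ct^{1+\varepsilon}$.
\end{theorem}

\begin{proof}
We first make a modification that will rule out Seifert fibred spaces. Remove from $X$ a four-component unlink lying in a ball, and fill its components along the slopes $\mu+q\lambda$, where $\lambda$ is the longitude of framing $1$. The new $X$ has $O(t)$ tetrahedra. The new $N$ is congruent to the old one modulo $q$, and has four lens space summands with first homology $\ZZ/(q+1)$. Thus $\dim H_1(N;\ZZ/p)\geq4$ for any prime $p$ dividing $q+1$.

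A regular neighbourhood of the dual graph of $X$ is a handlebody of genus $g=O(t)$, and its complement is a compression body. Their common surface generates both, and it has $O(t)$ triangles in the second barycentric subdivision. Cut $X$ along this surface. Let $S$ be the surface minus an open triangle.

Let $V$ be a filter of genus $g$ given by Theorem~\ref{Thm:Filter}. Apply Lemma~\ref{Lem:Flips} to the two copies of $S$, using the same moves on both. Glue $V$ to one copy along its negative face, and glue its mirror image $\overline V$ to the other copy in the same way. Then identify the two new closed boundary surfaces by the identity. By Remark~\ref{Rem:Product}, the result is again $X$. So the links of $V$ and $\overline V$ form a framed link $L\subset X\subset N$. Its exterior in $X$ has a triangulation with $O(t^{1+\varepsilon})$ tetrahedra.

After any surgery on $L$, the common positive face of the two filters generates each filter, and hence each of the two sides. So the surgered copy of $V$ generates $N_n$. It follows that $L$ is forcing in $N$. Proposition~\ref{Prop:Generic}, applied with modulus $q(q+1)$, gives a small manifold $M=N_n$. It is congruent to $N$ modulo $q$ and modulo $p$. In particular $\dim H_1(M;\ZZ/p)\geq4$.

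By geometrisation, $M$ is hyperbolic or Seifert fibred. The fundamental group of a Seifert fibred space with no essential torus has rank at most three, so $M$ is hyperbolic. Finally, $M$ is a Dehn filling of a manifold with $O(t^{1+\varepsilon})$ tetrahedra. Simplicial volume is at most the number of tetrahedra, does not increase under Dehn filling, and is proportional to hyperbolic volume~\cite[Chapter~6]{Thurston}. Hence $\vol(M)=O(t^{1+\varepsilon})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Main}]
The connected sum of $g$ copies of $S^2\times S^1$ has a triangulation with $O(g)$ tetrahedra. Apply Theorem~\ref{Thm:General} to it with $q=2$, to obtain $M_g$. Congruence modulo $2$ gives $H_1(M_g;\ZZ/2)\cong(\ZZ/2)^g$. So the rank and the Heegaard genus are at least $g$, and $\tw(M_g)>g/24-1$ by~\eqref{Eqn:HSW}. The volumes tend to infinity by~\cite[Theorem~1.1]{MP}. On the other hand, $\vol(M_g)^{1-\varepsilon}=O(g^{1-\varepsilon^2})$, which is less than $g/24-1$ for large $g$.
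\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Congruent}]
By work of J{\o}rgensen and Thurston, $N$ is obtained by Dehn filling some boundary tori of a manifold with $O(\vol(N))$ tetrahedra~\cite[Theorem~1.1]{KR}. Apply Theorem~\ref{Thm:General}.
\end{proof}

\begin{corollary}\label{Cor:Cusps}
For every $\varepsilon>0$ there is a constant $C$ such that, for each $r\geq1$, there is a small hyperbolic 3-manifold with $r$ cusps and volume at most $Cr^{1+\varepsilon}$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{Thm:General} to the exterior of the $r$-component unlink, which has a triangulation with $O(r)$ tetrahedra.
\end{proof}

\end{document}
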